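\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\rH{{\mathrm H}}
\def\mo{{\mathfrak o}}
\def\mm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fr{{\mathfrak r}}
\def\ra{\rightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\step}[1]{\medskip\noindent{\em Step #1.}}

\begin{document}
\title[Sylow subgroups of Galois groups]{Sylow subgroups of Galois groups of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an $\ell$-Sylow subgroup of the absolute Galois group of a function field of dimension at least two, over an uncountable algebraically closed field, determines its fixed field. In characteristic zero, every profinite group with this Sylow subgroup is an absolute Galois group, modulo a normal subgroup of order prime to $\ell$.
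\end{abstract}

\maketitle

\section*{Introduction}

In this paper we determine all profinite groups which share a Sylow subgroup with the absolute Galois group of $\C(x_1,\dots,x_n)$, for $n\ge2$. Up to a normal subgroup of coprime order, they are themselves absolute Galois groups. We deduce this from a reconstruction theorem for the Sylow subgroup, and we also prove a section conjecture for that subgroup.

Fix a prime $\ell$. Ground fields, denoted by $k$ and $l$, are algebraically closed of characteristic different from $\ell$. For a field $F\supset k$, let $G_F$ be its absolute Galois group. After a choice of a root of unity, the norm residue theorem \cite{Voe} identifies
$$
\rH^*(F):=\rH^*(G_F,\Z/\ell)=\mathrm K^M_*(F)/\ell .
$$

Bogomolov's program \cite{Bog91} seeks to recover a function field $K=k(X)$ of dimension $n\ge2$ from small quotients of $G_K$. It was carried out over $\bar\F_p$ in \cite{BT08}, \cite{BT11}, and \cite{Pop}, and recently over all $k$ in \cite{OA1}. By \cite{OA2}, the ring $\rH^*(K)$ already suffices; see \cite{Top16} for an earlier result of this kind. A Galois-theoretic criterion for sections of fibrations was proposed and studied in \cite{GTPG} and \cite{BRT}.

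These results leave open the question of {\em which} groups occur as $G_K$. Bogomolov suggested approaching their structure through Sylow subgroups \cite{Bog95}. Every $K$ is an extension of degree prime to $\ell$ of a purely transcendental field: embed $X$ with degree divisible by $\ell$ and project from a smooth point. Thus the $\ell$-Sylow subgroup of $G_K$ is a universal group
$$
P_{k,n},
$$
depending only on $k$ and $n$. For $n=1$ it is free. We show that for $n\ge2$ and uncountable $k$ it is rigid, and that it controls every profinite group containing it as a Sylow subgroup.

We call a perfect field $F\supset k$ {\em $\ell$-finite}, of dimension $n$, if it is algebraic over a subfield $k(x_1,\dots,x_n)$, with $x_i$ algebraically independent, and the supernatural degree of this extension is not divisible by $\ell^\infty$. Examples are perfect closures of function fields and the fixed field of $P_{k,n}$ in $\bar K$.

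\begin{thm}\label{thm:isom}
Let $F|k$ and $E|l$ be $\ell$-finite. Assume that $k$ is uncountable and that $\dim F\ge2$.
\begin{enumerate}
\item Every isomorphism of graded rings $\psi:\rH^*(F)\ra\rH^*(E)$ is given in degree one by $f\mapsto\sigma(f)^\epsilon$, for some $\epsilon\in\F_\ell^\times$ and some field isomorphism $\sigma:F\ra E$ with $\sigma(k)=l$.
\item Every isomorphism of profinite groups $G_E\ra G_F$ has the form $g\mapsto\sigma^{-1}g\sigma$, for a field isomorphism $\sigma:\bar F\ra\bar E$.
\end{enumerate}
In both cases $\sigma$ is unique up to a power of Frobenius.
\end{thm}

In particular, $P_{k,n}$ determines $k$ and $n$, and all its automorphisms come from fields. For a profinite group $G$, write $O_{\ell'}(G)$ for its largest closed normal subgroup of order prime to $\ell$.

\begin{thm}\label{thm:recog}
Let $k$ be uncountable of characteristic zero, $n\ge2$, and $F$ the fixed field of $P=P_{k,n}$. Let $G$ be any profinite group having $P$ as an $\ell$-Sylow subgroup. Then the action of $P$ on $\bar F$ extends uniquely to a continuous action of $G$. This action preserves $k$, and its kernel is $O_{\ell'}(G)$. Thus
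$$
G/O_{\ell'}(G)=G_{F_0},
$$
for a subfield $F_0\subseteq F$ with $[F:F_0]$ prime to $\ell$.
\end{thm}

Conversely, $P$ is a Sylow subgroup of $G_{F_0}$ for every such $F_0$. Call $G$ {\em admissible} if its $\ell$-Sylow subgroup is isomorphic to $P$, if $O_{\ell'}(G)=1$, and if the resulting action on $k$ is trivial. By Theorem~\ref{thm:isom}, this is a property of $G$ alone.

\begin{coro}\label{coro:char}
For $k$ and $n$ as in Theorem~\ref{thm:recog}, the absolute Galois groups of function fields of dimension $n$ over $k$ are exactly those admissible groups which are not closed subgroups, of infinite index prime to $\ell$, of another admissible group.
\end{coro}

We turn to sections.

\begin{thm}\label{thm:section}
Let $E|l$ be $\ell$-finite of dimension $\ge2$, with $l$ uncountable, and let $F\supset E$ be any field. Let
$$
\psi:F^\times\ra\rH^1(E)
$$
be a homomorphism extending the natural map on $E^\times$, such that $\{\psi(f),\psi(1-f)\}=0$ for all $f\neq0,1$. Then there is a valuation of $F$, trivial on $E$ and with residue field $E$, such that $\psi$ sends each unit to the class of its residue.
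\end{thm}

When $E$ is the perfect closure of a function field, this is a form of \cite[Conjecture 1]{BRT}, with symbols in place of commuting pairs. The Sylow case gives a criterion for multisections.

\begin{coro}\label{coro:index}
Let $L$ be a function field of dimension $\ge2$ over an uncountable $l$, and $X$ a smooth proper geometrically integral variety over $L$. Then $X$ has a zero-cycle of degree prime to $\ell$ if and only if $G_{L(X)}\ra G_L$ splits over an $\ell$-Sylow subgroup of $G_L$.
\end{coro}

Theorem~\ref{thm:isom} is false over every countable ground field, see Section~\ref{sect:countable}. We do not know whether $P_{k,n}$ determines $k$ in that case. For Sylow subgroups of $G_{\mathbb Q}$ see \cite{BJN}, and for reconstruction of some infinite extensions of $\mathbb Q$ see \cite{MST}.

The proof of Theorem~\ref{thm:isom} follows Bogomolov's plan: valuations, then one-dimensional subfields, then field operations. For function fields, part (1) is contained in \cite{OA2}, whose proof bounds the supports of the classes $\psi(x-a)$, $a\in k$, on a fixed model. In our setting there are two new difficulties:
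\begin{itemize}
\item There is no fixed model: the classes $\psi(x-a)$ may lie in uncountably many different finite extensions.
\item These classes may be unramified, and orthogonal unramified classes need not come from a curve. For example, all pullbacks of classes from a supersingular elliptic curve are mutually orthogonal.
\end{itemize}
In Section~\ref{sect:one} we find one-dimensional subfields by amalgamating two valuations with independent fields of definition. In Section~\ref{sect:descent} a norm argument produces the missing model. The field operations are then read off from values at points, as in \cite{OA2}, with the help of a definability theorem, as in \cite{Zil}. Theorem~\ref{thm:recog} rests on an automatic continuity argument, given in Section~\ref{sect:recog}. The use of generic parameters in Section~\ref{sect:sections} is related to \cite{Bre}. We do not use the results of \cite{OA1} or \cite{OA2}.

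\section{Basic field theory}\label{sect:fields}

Throughout, $p$ is the characteristic exponent, ``general'' means ``in a dense Zariski open set'', and ``almost all'' means ``all but finitely many''. We write $\rH^1$ multiplicatively and use the same letter for a function and its class. Constants are trivial in $\rH^1$, and $f_1+f_2=f_3$ implies
\begin{equation}\label{eqn:three}
\{f_1,f_2\}+\{f_2,f_3\}+\{f_3,f_1\}=0.
\end{equation}
Recall that $\rH^m$ vanishes on fields of transcendence degree $<m$ over an algebraically closed field.

We use Bertini's theorem in the following form \cite[Th\'eor\`eme 6.3]{Jou}. Let $Z\ra\P^m$ be a nonconstant morphism from an integral variety. The components of the preimage of a general hyperplane have multiplicity a power of $p$. If the image has dimension $\ge2$, this preimage is irreducible. In that case a given nontrivial class in $\rH^1(k(Z))$ stays nontrivial on it, by irreducibility for the Kummer cover.

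Let $F|k$ be $\ell$-finite. A {\em level} of $F$ is a finitely generated subextension $K|k$ with $F|K$ algebraic of degree prime to $\ell$. Any finite subset of $F$ lies in a level, and $\rH^*(K)$ injects into $\rH^*(F)$. Given a transcendence basis, there is a level separable over it. Finite extensions of $F$ are $\ell$-finite. No nonconstant element is infinitely $\ell$-divisible, so $F$ determines $k$.

A {\em one-dimensional subfield} $C\subset F$ is always assumed to contain $k$ and to be algebraically closed in $F$. We write $C_x$ for the one containing $x\notin k$. Then $\rH^1(C)\subseteq\rH^1(F)$. If $K$ is a level and $B=K\cap C\ne k$, then $K|B$ is regular. Hence $C$ is $\ell$-finite, with level $B$. In particular, $\rH^1(k(x))\ra\rH^1(F)$ has finite kernel. We identify a level of $C$ with its smooth projective curve.

\begin{lemm}\label{lemm:symbol}
If $y_1,\dots,y_m\in F$ are algebraically independent over $k$, then $\{y_1-c_1,\dots,y_m-c_m\}\ne0$, for general $(c_1,\dots,c_m)\in k^m$.
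\end{lemm}

\begin{proof}
Complete the $y_i$ to a transcendence basis and choose a level separable over it. Take the iterated residue at a point where a model is \'etale over affine space.
\end{proof}

Assume that $n=\dim F\ge2$. Let $B$ be a smooth curve with $k(B)\subset F$, and $C$ the one-dimensional subfield containing $k(B)$. Choose a level $K$ separable over $k(B)$. For general $\fp\in B(k)$, the fiber over $\fp$ of a model of $K$ is reduced; choose one of its components. The corresponding valuation has a prolongation $\nu_\fp$ to $F$ with ramification index and residue degree prime to $\ell$. Indeed, this holds in finite subextensions, by the formula $\sum ef=[K':K]$, and we pass to the inverse limit. The residue field of $\nu_\fp$ is $\ell$-finite of dimension $n-1$. Let
$$
\chi_\fp:\rH^1(F)\ra\F_\ell
$$
be the character of $\nu_\fp$, which extends $\ord_\fp$. Let $U_\fp\subset\rH^1(F)$ be the image of the principal units. When $B$ is the $x$-line we write $\nu_a,\chi_a,U_a$, for $a\in k$.

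\begin{lemm}\label{lemm:fibers}
Each of the following holds for almost all $\fp$.
\begin{enumerate}
\item A given $f\in F^\times$ is a unit for $\nu_\fp$.
\item A given $f\in\rH^1(F)\setminus\rH^1(C)$ is not in $U_\fp$.
\item A suitable symbol $\{f_1,\dots,f_{n-1}\}$, independent of $\fp$, is not in the ideal of $\rH^*(F)$ generated by $U_\fp$.
\item For a given one-dimensional subfield $C'\ne C$, the valuation $\nu_\fp$ is trivial on $C'$, and $\rH^1(C')\cap U_\fp$ is finite.
\end{enumerate}
In particular, a class orthogonal to $x-a$ for infinitely many $a\in k$ lies in $\rH^1(C_x)$.
\end{lemm}

\begin{proof}
(1) is clear. For (2), take a level $K'\supseteq K$ containing $f$. The Kummer cover of $f$ has geometrically irreducible generic fiber over the curve $K'\cap C$. So $f$ is nontrivial on almost all fibers, and hence in the residue field of $\nu_\fp$.

For (3), complete a separating element of $k(B)$ to a separating basis of $K$ by $y_1,\dots,y_{n-1}$, and put $f_i=y_i-c_i$, with $c_i$ general. As in Lemma~\ref{lemm:symbol}, the symbol is nonzero on every component of a general fiber. The specialization map to the cohomology of the residue field kills $U_\fp$.

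For (4), components of general fibers dominate a fixed curve in $C'$. The residue field is $\ell$-finite, so it contains only finitely many Kummer extensions of $C'$.

Finally, $\{u,x-a\}=0$ and $\chi_a(u)=0$ imply $u\in U_a$, so the last claim follows from (1) and (2).
\end{proof}

\begin{lemm}\label{lemm:moebius}
Let $x,y\in F\setminus k$. Assume that for infinitely many $a\in k$ there is a $b\in k$ such that $x-a$ and $y-b$ generate the same subgroup of $\rH^1(F)$. Then $y=\mu(x^q)$, for some $\mu\in\mathrm{PGL}_2(k)$ and $q\in p^{\Z}$. Moreover, $b=\mu(a^q)$ for almost all such pairs.
\end{lemm}

\begin{proof}
Each $b$ occurs for only finitely many $a$, and conversely. Take a normal projective model of a level containing $x$ and $y$. For general $a$, the zeros of $x-a$ have multiplicity prime to $\ell$ and are not poles of $y$. So $y-b$ vanishes on all of them. It follows that $(x,y)$ maps onto a plane curve, which meets the line $x=a$ only in $(a,b)$. The same holds for the line $y=b$. Thus both projections of this curve are purely inseparable.
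\end{proof}

\begin{coro}\label{coro:unique}
Let $\sigma,\tau:F\ra E$ be embeddings of $\ell$-finite fields of positive dimension, both mapping $k$ onto $l$. If $\sigma(f)$ and $\tau(f)$ generate the same subgroup of $\rH^1(E)$ for all $f$, then $\tau=\sigma^q$, for some $q\in p^\Z$.
\end{coro}

\begin{proof}
For $x\notin k$ we have $\tau(x)=\mu(\sigma(x)^q)$, and $\tau(a)=\mu(\sigma(a)^q)$ for almost all $a\in k$. So $\mu$ agrees almost everywhere with a field automorphism of $l$. It is therefore additive and multiplicative, i.e., $\mu=\mathrm{id}$. The number $q$ is determined by the restrictions to $k$.
\end{proof}

\section{Valuations}\label{sect:val}

Characters $\chi,\eta:E^\times\ra\F_\ell$ form a {\em $c$-pair} if
$$
\chi(f)\eta(1-f)=\chi(1-f)\eta(f),\quad\text{for all } f\neq0,1.
$$
This depends only on the ring $\rH^*(E)$. If $\chi$ vanishes on the units $\mo_\omega^\times$ of a valuation $\omega$ and $\eta$ vanishes on $1+\mm_\omega$, they form a $c$-pair. We need the converse, see \cite{AEJ}, \cite{BT02}, and \cite[Theorem 1(1) and Part 1]{Top17}.

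\begin{prop}\label{prop:cpair}
Let $E\supset l$ be a field and $\chi,\eta$ linearly independent characters forming a $c$-pair. There is a valuation $\omega$ of $E$ such that both vanish on $1+\mm_\omega$, and a nonzero linear combination of them vanishes on $\mo_\omega^\times$.
\end{prop}

From now until the end of Section~\ref{sect:proof}, $F$, $E$ and $\psi$ are as in Theorem~\ref{thm:isom}. By Lemma~\ref{lemm:symbol}, $\dim E=\dim F=n$. Since $\rH^1(E)$ is uncountable, so is $l$. Thus everything we prove applies to $\psi^{-1}$ as well. Fix $B$ and $C$ as in Section~\ref{sect:fields}. The following consequence of Proposition~\ref{prop:cpair} is standard.

\begin{lemm}\label{lemm:transport}
For almost all $\fp$ there is a valuation $\omega_\fp$ of $E$ such that $\chi_\fp\circ\psi^{-1}$ vanishes on its units, and
$$
\psi^{-1}(1+\mm_{\omega_\fp})\subseteq U_\fp.
$$
\end{lemm}

\begin{proof}
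Let $\chi=\chi_\fp\circ\psi^{-1}$, and let $\mathcal D$ be the space of characters vanishing on $\psi(U_\fp)$. Every $\eta\in\mathcal D$ forms a $c$-pair with $\chi$. The residue field of $\nu_\fp$ contains an $f$ such that $f$ and $1-f$ are independent in $\rH^1$. So there are $\eta_1,\eta_2\in\mathcal D$ which do not form a $c$-pair.

We first show that $\chi$ vanishes on the units of some valuation. If not, Proposition~\ref{prop:cpair} gives valuations $\omega_i$ such that $\chi$ vanishes on $1+\mm_{\omega_i}$ and, after adding a multiple of $\chi$, the character $\eta_i$ vanishes on $\mo_{\omega_i}^\times$. These valuations are incomparable, since otherwise $\eta_1,\eta_2$ would form a $c$-pair. By approximation, $(1+\mm_{\omega_1})(1+\mm_{\omega_2})$ is the group of units of their finest common coarsening, a contradiction.

Thus $\chi$ factors through a valuation $\omega$. After coarsening, $\chi$ vanishes on no nonzero convex subgroup of the value group. It remains to show that $\eta(1-f)=0$, for $\eta\in\mathcal D$ and $0\ne f\in\mm_\omega$. If $\chi(f)\ne0$, this follows from the $c$-pair identity. Otherwise, choose $g$ with $0<\omega(g)<\omega(f)$ and $\chi(g)\ne0$. Then $1-f=(1-g)(1-h)$, where $\omega(h)=\omega(g)$, and we apply the first case to $g$ and $h$.
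\end{proof}

\begin{lemm}\label{lemm:trivial}
Let $E_0\subset E$ be a countable subfield. For all but countably many $\fp$,
\begin{enumerate}
\item $\psi^{-1}(E_0^\times)\cap U_\fp\subseteq\rH^1(C)$, and
\item $\omega_\fp$ is trivial on $E_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may enlarge $E_0$ to contain all roots of unity and two elements algebraically independent over $l$. Then (1) follows from Lemma~\ref{lemm:fibers}(2). If (1) holds and (2) fails, we can find $s,s'\in E_0\cap\mm_{\omega_\fp}$ which are algebraically independent over $l$. For all roots of unity $\zeta,\zeta'$, the classes $1-\zeta s$ and $1-\zeta's'$ lie in $\psi(\rH^1(C))$. Hence they are orthogonal, contradicting Lemma~\ref{lemm:symbol}.
\end{proof}

\section{One-dimensional subfields}\label{sect:one}

Fix a transcendence basis $t$ of $E|l$. For an algebraically closed subfield $l'\subset l$, let $E(l')$ be the algebraic closure of $l'(t)$ in $E$. We say that its elements are {\em defined over} $l'$. Every element of $E$ is defined over a field of finite transcendence degree over the prime field.

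\begin{lemm}\label{lemm:delta}
Let $(l_i)$ be an uncountable family of subfields of $l$, each of finite transcendence degree. There are an uncountable subfamily and a countable algebraically closed $l_0\subset l$, containing any prescribed countable set, with the following property. For every countable field $l'\supseteq l_0$, all but countably many of the $l_0l_i$ are algebraically independent of $l'$ over $l_0$.
\end{lemm}

\begin{proof}
Choose $l_0$ and the subfamily so that the transcendence degree of $l_0l_i|l_0$ is constant and as small as possible.
\end{proof}

Whenever we apply this lemma, we replace $l_i$ by the algebraic closure of $l_0l_i$ and put $E_i:=E(l_i)$. We also arrange that $lE_0$ contains a level. The field $E_0$ is countable, perfect, and algebraically closed in $E$. So each $E_i|E_0$ is regular.

\begin{prop}\label{prop:one}
There is a bijection $C\mapsto C'$ between the one-dimensional subfields of $F$ and those of $E$, such that $\psi(\rH^1(C))=\rH^1(C')$.
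\end{prop}

\begin{proof}
Let $C=C_x$, and consider the valuations $\omega_a$ attached to the $x$-line. Apply Lemma~\ref{lemm:delta} to fields of definition of the classes $\psi(x-a)$. We may assume that the classes $\psi(f_j)$, with $f_j$ as in Lemma~\ref{lemm:fibers}(3), are represented in $E_0$. We obtain $a_1,a_2\in k$ such that
\begin{itemize}
\item $u_i:=\psi(x-a_i)$ is represented in $E_i$, for $i=1,2$,
\item $l_1$ and $l_2$ are algebraically independent over $l_0$,
\item Lemmas~\ref{lemm:fibers}(3) and~\ref{lemm:trivial} hold for $a_1$ and $a_2$.
\end{itemize}
Let $\omega_i$ be the restriction of $\omega_{a_i}$ to $E_i$, with value group $\Gamma_i$ and residue field $M_i\supseteq E_0$. Then $\omega_i(u_i)\notin\ell\Gamma_i$. Let $\lambda_i\subset M_i$ be the residue field of $l_i$. It is algebraically closed, of finite transcendence degree over $l_0$.

\step{1} {\em The transcendence degree of $\lambda_2E_0|\lambda_2$ is at least $n-1$.}
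Otherwise $\{\psi(f_1),\dots,\psi(f_{n-1})\}$ vanishes in the residue field of $\omega_{a_2}$. It then lies in the ideal generated by $1+\mm_{\omega_{a_2}}$. This contradicts Lemmas~\ref{lemm:transport} and~\ref{lemm:fibers}(3).

\step{2} {\em In every free compositum $M$ of $M_1$ and $M_2$ over $E_0$, the fields $\lambda_1$ and $\lambda_2$ are algebraically dependent over $l_0$.}

The fields $E_1,E_2$ are regular and algebraically independent over $E_0$, hence linearly disjoint. Extend $\omega_1$ to $E_1E_2$, trivially on $E_2$. Then extend $\omega_2$ to the residue field $M_1E_2$, trivially on $M_1$. All extensions of $E_0$ are separable, so neither operation changes the value group. The second can be chosen to have residue field $M$. The composite is a valuation $\omega$ of $E_1E_2$, extending both $\omega_i$, with value group $\Gamma_1\oplus\Gamma_2$. The values of $u_1,u_2$ are independent modulo $\ell$.

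Assume that $\lambda_1,\lambda_2$ are independent, hence linearly disjoint, over $l_0$. A finite-dimensional $l_0$-subspace of $l_i$ has a basis whose leading terms are linearly independent over $l_0$. Products of two such bases have the same property. Hence the value group of $l_1l_2$ is $\omega(l_1^\times)\oplus\omega(l_2^\times)$, which is divisible.

Now adjoin a transcendence basis $T$ of $l|l_1l_2$, with the Gauss valuation; this changes no value group. The inertia group of $l|l_1l_2(T)$ has order prime to $\ell$. So $\omega$ extends to $lE_1E_2$ with ramification index prime to $\ell$, and the values of $u_1,u_2$ remain independent modulo $\ell$. Therefore $\{u_1,u_2\}\ne0$ in $\rH^2(lE_1E_2)$, which injects into $\rH^2(E)$. But $\{x-a_1,x-a_2\}=0$, a contradiction.

\step{3} {\em Some $\tau\in E_0\setminus l_0$ has residue in $\lambda_1$.}
Let $s=(s_1,\dots,s_r)$ be a transcendence basis of $\lambda_2|l_0$. The relations among the $s_j$ over $E_0$ form a prime ideal, of height at most one by Step 1, and nonzero by Step 2. Let $Q$ be a generator having one coefficient equal to $1$. Not all its coefficients lie in $l_0$.

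Each irreducible factor $Q_1$ of $Q$ over $M_1$ generates the ideal of relations of $s$ over $M_1$ in some free compositum $M$. By Step 2, $Q_1$ divides a nonzero polynomial over $\lambda_1$. Since $\lambda_1$ is algebraically closed, $Q_1$ is proportional to a polynomial over $\lambda_1$. Thus all coefficients of $Q$ lie in $\lambda_1$.

\step{4} Note that $\tau\notin l$. For $c\in l_0$, the residue of $\tau-c$ is a nonzero element of $\lambda_1$, hence an $\ell$-th power. So $\psi^{-1}(\tau-c)\in U_{a_1}$, and $\psi^{-1}(\tau-c)\in\rH^1(C)$ by Lemma~\ref{lemm:trivial}(1). Every class in $\psi(\rH^1(C))$ is therefore orthogonal to all these $\tau-c$. By Lemma~\ref{lemm:fibers}, it lies in $\rH^1(C')$, where $C':=C_\tau$.

The same argument for $\psi^{-1}$ gives
$$
\rH^1(C)\subseteq\psi^{-1}(\rH^1(C'))\subseteq\rH^1(C''),
$$
for some $C''$. By Lemma~\ref{lemm:symbol}, $C=C''$.
\end{proof}

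\begin{coro}\label{coro:const}
For any curve $B$ as in Section~\ref{sect:val}, almost all $\omega_\fp$ are trivial on $l$.
\end{coro}

\begin{proof}
Let $C_1\ne C$ be a one-dimensional subfield of $F$. By Lemmas~\ref{lemm:fibers}(4) and~\ref{lemm:transport}, only finitely many classes of $\rH^1(C_1')$ come from $1+\mm_{\omega_\fp}$. If $\omega_\fp$ were nontrivial on $C_1'$, there would be a nonconstant $s\in C'_1\cap\mm_{\omega_\fp}$. The elements $1-\zeta s$, with $\zeta$ a root of unity, would give infinitely many such classes.
\end{proof}

Thus $\omega_\fp$ lies over a point of any given level of $C'$. By Lemma~\ref{lemm:trivial}(2), this point avoids a prescribed finite set, for all but countably many $\fp$.

\section{Descent to a finite level}\label{sect:descent}

\begin{prop}\label{prop:descent}
For every $x\in F\setminus k$ there is a level $B_x$ of $C_x'$ such that $\psi(x-a)\in\rH^1(B_x)$, for all $a\in k$.
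\end{prop}

\begin{proof}
Choose $y$ algebraically independent of $x$ and put $z=x+y$. Let $C_1,C_2,C_3\subset E$ correspond to $C_x,C_y,C_z$. Choose a level $L$ such that each $B_i:=L\cap C_i$ is nonconstant. On a model of $L$, a general fiber over $B_3$ is reduced, and its components dominate $B_1$ and $B_2$.

By the end of Section~\ref{sect:one}, for some $c\in k$ the class $w:=\psi(z-c)$ is ramified at a place of $C_3$ over such a general point. Make a finite base change of $B_3$ inside $C_3$, so that $w\in\rH^1(L)$. We obtain a divisorial valuation $D$ of $L$, trivial on $B_1$ and $B_2$, with $D(w)\not\equiv0\pmod\ell$.

Consider finite separable extensions $B_i'$ of $B_i$ inside $C_i$, for $i=1,2$. Let $M$ be the separable closure of $B_1B_2$ in $L$. Choose $B_1',B_2'$ minimizing $[MB_1'B_2':B_1'B_2']$, and replace $B_i$ by $B_i'$ and $L$ by $LB_1'B_2'$. This extension is unramified over $D$, so a prolongation of $D$ has the same properties. After this replacement,
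$$
L':=L\otimes_{B_1}B_1'\otimes_{B_2}B_2'
$$
is a field for all further $B_1',B_2'$, and thus is a level. Let $R$ be the residue field of $D$. The prolongations of $D$ to $L'$ are unramified, and their residue fields are the factors of
$$
R':=R\otimes_{B_1}B_1'\otimes_{B_2}B_2'.
$$

Given $a$, choose $B_1',B_2'$ in which $u=\psi(x-a)$ and $v=\psi(y-c+a)$ are represented. Their degrees $d_1,d_2$ are prime to $\ell$. By \eqref{eqn:three},
$$
\{u,v\}+\{v,w\}+\{w,u\}=0\quad\text{in }\rH^2(L').
$$
Taking residues at all prolongations of $D$, we find that $u/v$ is an $\ell$-th power in $R'$. Write $\mathrm Nu\in B_1$ and $\mathrm Nv\in B_2$ for the norms. Modulo $\ell$-th powers we get, successively,
$$
u^{d_2}=\mathrm Nv\ \text{ in }R\otimes_{B_1}B_1',\qquad
(\mathrm Nu)^{d_2}=(\mathrm Nv)^{d_1}\ \text{ in }R.
$$
Hence $u^{d_1}/\mathrm Nu$ is an $\ell$-th power in $R\otimes_{B_1}B_1'$. It therefore lies in the kernel of $\rH^1(C_1)\ra\rH^1(RC_1)$, for a fixed compositum over $B_1$. This kernel is finite, since $RC_1$ is finitely generated over $C_1$, and it does not depend on $a$. Take for $B_x$ a level containing $B_1$ and representatives of the kernel.
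\end{proof}

\section{Proof of Theorem~\ref{thm:isom}}\label{sect:proof}

For each $x\in F\setminus k$, fix $B_x$ as in Proposition~\ref{prop:descent}. For $\fp\in B_x(l)$ and $a\in k$, put
$$
m_x(\fp,a):=\ord_\fp\psi(x-a)\in\F_\ell.
$$
Call $\fp$ {\em simple} if $m_x(\fp,a)\ne0$ for exactly one $a$, and denote this $a$ by $\xi_x(\fp)$. The fibers of $\xi_x$ are finite.

\step{1} {\em Almost all $a\in k$ are values of $\xi_x$, and all but countably many points of $B_x$ are simple.}

For almost all $a$, Corollary~\ref{coro:const} shows that $\chi_a\circ\psi^{-1}$ restricts on $B_x$ to a nonzero multiple of some $\ord_\fp$. Since $\chi_a(x-b)\neq0$ only for $b=a$, this $\fp$ is simple and $\xi_x(\fp)=a$.

For the second claim we use $\psi^{-1}$ and the curve $B_x$. Choose a separating function $\tau$ on $B_x$. By Proposition~\ref{prop:descent}, there is a level $A\ni x$ of $C_x$ containing all classes $\psi^{-1}(\tau-c)$. For almost all $\fp$, the character $\chi_\fp\circ\psi$ factors through a valuation trivial on $k$, and it is nonzero on $\psi^{-1}(\tau-\tau(\fp))$. So it restricts on $A$ to a nonzero multiple of the order at some point. For all but countably many $\fp$ this point of $A$ is general. Then exactly one of the functions $x-a$ has nonzero order there, and this order is a power of $p$.

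\step{2} Let $x,y$ be algebraically independent, and let $z=x\circ y$ be their sum or their product. The product of $\rH^1(C_x)$, $\rH^1(C_y)$ and $\rH^1(C_z)$ in $\rH^3(F)$ is zero. By Lemma~\ref{lemm:symbol}, the subfields $B_x,B_y,B_z\subset E$ generate the function field of a surface
$$
S\subset B_x\times B_y\times B_z.
$$
We claim that there are a dense open $S^\circ\subset S$ and $e_1,e_2,e_3\in\F_\ell^\times$ with the following property. Let $(\fp,\fq,\fr)\in S^\circ$ and $a,b\in k$, with $a\ne0$ in the case of the product. Then:
\begin{itemize}
\item[($*$)] if two of $e_1m_x(\fp,a)$, $e_2m_y(\fq,b)$, $e_3m_z(\fr,a\circ b)$ are nonzero, then all three are equal.
\end{itemize}

Consider the sum. The classes $f_1=\psi(x-a)$, $f_2=\psi(y-b)$, $f_3=\psi(z-a-b)$ satisfy \eqref{eqn:three} in a fixed level containing $l(S)$. Specializing along a flag of divisors dominating $S$, they satisfy it on a fixed smooth surface $Y$, generically finite over $S$. Let $\pi_i$ be the three projections of $Y$. After shrinking $Y$, each map $(\pi_i,\pi_j)$ is quasi-finite, with constant local degree $q_{ij}$, a power of $p$.

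Let $s\in Y$ lie over $(\fp,\fq,\fr)$, and let $m_i$ be the order of $f_i$ at $\pi_i(s)$. Take the residues of \eqref{eqn:three} along the components of the fiber of $\pi_3$ through $s$, and add their orders at $s$. The term $\{f_1,f_2\}$ has no residue, and we obtain
$$
m_3(q_{13}m_1-q_{23}m_2)=0.
$$
Together with the two analogous identities this gives ($*$), with $e_1=q_{23}^{-1}$, $e_2=q_{13}^{-1}$, $e_3=q_{12}^{-1}$.

For the product, use $z-ab=y(x-a)+a(y-b)$. This adds to \eqref{eqn:three} the terms $\{\psi(y),f_2\}=0$ and $\{f_3,\psi(y)\}$. The latter contributes nothing if $\psi(y)$ is unramified at $\fq$. The claim follows.

Now let $z=x+y$. For general $\fr$, the fiber of $S^\circ$ over $\fr$ contains a point with $\fp$ and $\fq$ simple, by Step 1. Then $\fr$ is simple, by ($*$). Every nonconstant element is such a sum, so almost all points of every $B_x$ are simple. After shrinking $S^\circ$ we have, for both operations,
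\begin{equation}\label{eqn:law}
\xi_z(\fr)=\xi_x(\fp)\circ\xi_y(\fq),\quad\text{for }(\fp,\fq,\fr)\in S^\circ.
\end{equation}
By ($*$), the multiplicity $m_x(\fp,\xi_x(\fp))$ is the same for almost all $\fp$.

\step{3} {\em The ground field.}
Let $z=x+y$. Choose cofinite sets $B_x^\circ,B_y^\circ$ of simple points and an integer $N$ such that, for each $\fp\in B_x^\circ$, all but at most $N$ points $\fq\in B_y^\circ$ give a pair in the image of $S^\circ$. Let $N'$ be the number of elements of $k$ not in $\xi_y(B_y^\circ)$. Fix $2N+N'+1$ distinct elements $c_i\in k$.

Let $\fp,\fp'\in B_x^\circ$. By \eqref{eqn:law} and counting, $\xi_x(\fp)=\xi_x(\fp')$ if and only if there are points
$$
(\fp,\fq,\fr),\ (\fp',\fq,\fr')\in S^\circ,\quad\text{with }\fr,\fr'\in\xi_z^{-1}(c_i)\text{ for some }i.
$$
The sets $\xi_z^{-1}(c_i)$ are finite, so this equivalence relation is constructible. Pass to the quotient and add finitely many points. Then $\xi_x$ identifies $k$ with a set $k_x$ definable in the field $l$; recall that $l$ eliminates imaginaries.

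By \eqref{eqn:law}, the maps $a\mapsto a+b$ from $k_x$ to $k_z$ are definable, for almost all $b$. Composing them with each other's inverses, we see that all translations of $k_x$ are definable. Hence so is the identity $k_x\ra k_z$, and similarly $k_y\ra k_z$. So the definable structure on $k$ does not depend on $x$. In the same way, multiplication by each constant is definable.

By \eqref{eqn:law} and the definability of translations, the group laws of $k$ and of $k^\times$ are definable on sets which contain $(a,c)$ for each $a$ and almost all $c$. Now $a\circ b=e$ if and only if $a\circ(b\circ c)=e\circ c$ for almost all $c$, and the latter is a definable condition. Thus the field $k$ is definable in $l$.

An infinite field definable in an algebraically closed field is definably isomorphic to it \cite[Theorem 4.15]{Poi}. We obtain a field isomorphism $\sigma:k\ra l$ such that all maps $\sigma\circ\xi_x$ are definable.

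\step{4} {\em The embedding.}
Away from a finite set, $\sigma\circ\xi_x$ is given by a nonconstant element
$$
\sigma(x)\in C_x'
$$
of the perfect closure of $B_x$. It does not change when $B_x$ is enlarged. The identity $\sigma(x\circ y)=\sigma(x)\circ\sigma(y)$ holds by definition if $x$ or $y$ is constant, and by \eqref{eqn:law} if they are algebraically independent. If $x,y$ lie in a one-dimensional subfield, choose $y'$ outside it and expand $\sigma(x\circ y\circ y')$ in two ways. Thus $\sigma:F\ra E$ is a field embedding.

\step{5} {\em Comparison with $\psi$.}
By the end of Step 2, there is an $\epsilon_x\in\F_\ell^\times$ such that the classes
$$
\delta_x(a):=\psi(x-a)\,\sigma(x-a)^{-\epsilon_x}\in\rH^1(B_x)
$$
are unramified outside a finite set independent of $a$. Hence they take only finitely many values.

Let $x,y$ be algebraically independent, $\lambda\in k^\times$, and $z=x+\lambda y$. For general $\fr\in B_z$, put $c=\xi_z(\fr)$ and consider the valuation $\nu_\fr$ of $E$. It is trivial on $C_x'$ and $C_y'$, and $\chi_\fr(\psi(z-c))\ne0$. If $a+\lambda b=c$, the residue of \eqref{eqn:three} gives $\psi(x-a)=\psi(y-b)$ in $\rH^1$ of the residue field. Also $\sigma(x-a)=\sigma(y-b)$ there, since $\sigma(z-c)$ has residue zero. So
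\begin{equation}\label{eqn:delta}
\delta_x(a)/\delta_y(b)\equiv\sigma(x-a)^{\epsilon_y-\epsilon_x}\pmod{U_\fr}.
\end{equation}
Varying $a$ and using Lemma~\ref{lemm:fibers}(4), we find $\epsilon_x=\epsilon_y$. Thus $\epsilon=\epsilon_x$ does not depend on $x$. Put $\delta:=\psi\,\sigma^{-\epsilon}$.

Choose $\delta_0$ such that $\delta(y-b)=\delta_0$ for infinitely many $b$. By \eqref{eqn:delta} with $a=0$, the class $g=\delta(x)/\delta_0$ lies in infinitely many $U_\fr$. So $g\in\rH^1(C_z')$, for every $\lambda$. On a fixed level containing $g$, $\sigma(x)$ and $\sigma(y)$, the class $g$ is therefore trivial on the general member of each pencil
$$
\sigma(x)+\sigma(\lambda)\sigma(y)=\mathrm{const}.
$$
By Bertini's theorem, $g=1$. Applying this to $x$ and to $x^2$ gives $\delta(x)=1$. Thus $\psi=\sigma^\epsilon$.

Similarly, $\psi^{-1}$ is a power of an embedding $E\ra F$. By Corollary~\ref{coro:unique}, its composite with $\sigma$ is a power of Frobenius. So $\sigma$ is surjective. This proves (1), and uniqueness is Corollary~\ref{coro:unique}.

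\step{6} {\em Galois groups.}
An isomorphism $\phi:G_E\ra G_F$ gives isomorphisms $\rH^*(F_1)\ra\rH^*(E_1)$, for corresponding finite Galois extensions. Let $\sigma_1:F_1\ra E_1$ be given by (1). By Corollary~\ref{coro:unique}, we may normalize each $\sigma_1$ to extend a fixed $\sigma:F\ra E$, and then they are compatible. For $g\in G_E$, the maps $g\sigma_1$ and $\sigma_1\phi(g)$ agree on $\rH^1(F_1)$ and on $F$. So they are equal, by the same corollary, which also gives uniqueness. \qed

\section{Recognition of Galois groups}\label{sect:recog}

Here we prove Theorem~\ref{thm:recog}. For an open normal subgroup $N\subseteq G$, let $F_N$ be the fixed field of $P\cap N$, and let $G(N)$ be the normalizer of $P\cap N$ in $G$. These closed subgroups contain $P$ and increase as $N$ decreases. Since $P\cap N$ is a Sylow subgroup of $N$, the Frattini argument gives $G=N\cdot G(N)$. Thus
$$
\Gamma:=\bigcup_NG(N)
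$$
is a dense subgroup of $G$.

By Theorem~\ref{thm:isom} for $F_N$, conjugation by $g\in G(N)$ on $P\cap N$ is induced by a unique automorphism of $\bar F$. It preserves $F_N$ and $k$. By uniqueness, this defines an action of the abstract group $\Gamma$ on $\bar F$, extending that of $P$. Any action as in the theorem agrees with it on $\Gamma$, which proves the uniqueness statement.

\begin{lemm}\label{lemm:kummer}
Let $x\in F_{N_0}\setminus k$. For every $a\in k$ there is an open normal subgroup $N_a\subseteq G$ with the following property. If $N\subseteq N_0$ and $g\in N_a\cap G(N)$, then $x-a$ and $g(x)-g(a)$ generate the same subgroup of $\rH^1(F_N)$.
\end{lemm}

\begin{proof}
Choose $N_a$ so that $P\cap N_a$ fixes an $\ell$-th root of $x-a$. For $h\in P\cap N$ we have $[g,h]\in P\cap N_a$. So conjugation by $g$ preserves the kernel of the Kummer character of $x-a$ on $P\cap N$.
\end{proof}

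\begin{lemm}\label{lemm:orbits}
All orbits of $\Gamma$ on $\bar F$ are finite, and each $G(N)$ acts continuously.
\end{lemm}

\begin{proof}
Let $x\notin k$. We first show that the orbit of the subfield $k(x)$ is finite. Assume that $g_1,g_2,\ldots\in\Gamma$ send it to distinct subfields. For each $a$, the group $G/N_a$ is finite, so $g_i^{-1}g_j\in N_a$ for some $i\ne j$. Since $k$ is uncountable, one element $g=g_i^{-1}g_j$ lies in $N_a$ for infinitely many $a$. Choose $N\subseteq N_0$ with $g\in G(N)$. Lemmas~\ref{lemm:kummer} and~\ref{lemm:moebius}, applied in $F_N$, give $k(g(x))=k(x)$, a contradiction.

Let $y$ be algebraically independent of $x$, and assume that $g$ preserves the five subfields
\begin{equation}\label{eqn:five}
k(x),\quad k(y),\quad k(x+y),\quad k(xy),\quad k(xy+x).
\end{equation}
Then $g(x)=\mu_1(x)$ and $g(y)=\mu_2(y)$, with $\mu_i\in\mathrm{PGL}_2(k)$. The third subfield gives $\mu_1'(x)=\mu_2'(y)$, so that $g(x)=\lambda x+c_1$ and $g(y)=\lambda y+c_2$. The fourth gives $c_1=c_2=0$, and the fifth gives $\lambda=1$. Hence the stabilizer of $x$ has finite index. Every constant is a difference of nonconstant elements, so all orbits are finite.

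For continuity, it suffices to show that the stabilizer in $G(N)$ of each subfield $k(x)$ is open, and to apply this to \eqref{eqn:five}. We may shrink $N$ so that $F_N$ contains the orbit of $x$. By Lemma~\ref{lemm:moebius}, there is an $a$ such that $x-a$ does not generate the same subgroup of $\rH^1(F_N)$ as any $x'-b$, where $b\in k$ and $x'$ is a member of the orbit with $k(x')\ne k(x)$. By Lemma~\ref{lemm:kummer}, $N_a\cap G(N)$ preserves $k(x)$.
\end{proof}

Let $F_0\subseteq F$ be the fixed field of $\Gamma$. Since the orbits are finite, $\bar F|F_0$ is Galois and $\Gamma$ has dense image in $G_{F_0}$. In particular, $G_{F_0}$ preserves $k$.

\begin{lemm}\label{lemm:core}
We have $O_{\ell'}(G_{F_0})=1$.
\end{lemm}

\begin{proof}
Put $J=O_{\ell'}(G_{F_0})$. Let $M$ be the compositum of $k$ with a finite Galois extension of $F_0$. It is Galois over $F_0$. It is also $\ell$-finite, since it lies in a finite extension of $F$ and has dimension $n$. Every homomorphism $G_M\ra\Z/\ell$ vanishes on $J\cap G_M\supseteq[J,G_M]$. So $J$ preserves each line in $\rH^1(M)$, and it acts trivially on $M$ by Corollary~\ref{coro:unique}. These fields exhaust $\bar F$.
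\end{proof}

Let $\tilde G$ be the closure of the image of $\Gamma$ in $G\times G_{F_0}$. It surjects onto both factors. The groups $G(N)$ form a directed family, and they map continuously to $\tilde G$ by Lemma~\ref{lemm:orbits}. So every finite continuous quotient of $\tilde G$ is a continuous quotient of some $G(N)$. Since $P$ is a Sylow subgroup of each $G(N)$, it is a Sylow subgroup of $\tilde G$.

Both projections are injective on $P$, so their kernels have order prime to $\ell$. The kernel of $\tilde G\ra G$ embeds as a normal subgroup of $G_{F_0}$, and is trivial by Lemma~\ref{lemm:core}. We obtain a continuous surjection $G\ra G_{F_0}$ whose kernel has order prime to $\ell$. By Lemma~\ref{lemm:core}, this kernel is $O_{\ell'}(G)$. Finally, $P=G_F$ is a Sylow subgroup of $G_{F_0}$. This proves Theorem~\ref{thm:recog}.

\begin{proof}[Proof of Corollary~\ref{coro:char}]
By Theorem~\ref{thm:recog}, admissible groups are the groups $G_{F_0}$ with $k\subset F_0\subseteq F$ and $[F:F_0]$ prime to $\ell$. By uniqueness of the action, inclusions of index prime to $\ell$ between them correspond to inclusions of fields. If $F_0$ is finitely generated over $k$, it is finite over every such subfield. Otherwise, it has infinite degree, prime to $\ell$, over each of its levels.
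\end{proof}

\section{Sections}\label{sect:sections}

We now work under the assumptions of Theorem~\ref{thm:section}, with the notation of Lemma~\ref{lemm:delta}.

\begin{prop}\label{prop:value}
Let $f\in F\setminus E$, and put $u(a):=\psi(f-a)$, for $a\in E$. Either $u$ is constant, or there is a $\theta\in E$ such that $u(a)=\theta-a$ for all $a\ne\theta$.
\end{prop}

\begin{proof}
For $a\neq b$, the Steinberg relation gives
\begin{equation}\label{eqn:st}
\{u(a)/(a-b),\,u(b)/(a-b)\}=0.
\end{equation}
Let $x,y$ be two members of the basis $t$. Choose uncountably many
$$
a_i=c_{i0}+c_{i1}x+c_{i2}y,
$$
with all the $c_{ij}\in l$ algebraically independent. Apply Lemma~\ref{lemm:delta} to fields $l_i$ over which $a_i$ and $u_i:=u(a_i)$ are defined. We may assume that $c_{i0},c_{i1},c_{i2}$ are independent over $l_0$. Call $i,j$ {\em independent} if $l_i,l_j$ are independent over $l_0$.

\step{1} {\em Each $u_i$ comes from $L_0:=lE_0$.}
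Let $i,j$ be independent. Let $L_i|L_0$ be generated by a separable representative of $u_i$ in $E_i$, and define $L_j$ similarly. The Galois closures of $L_i$ and $L_j$ intersect in an extension defined over both $l_i$ and $l_j$. Specializing $l_j$ to $l_0$, we see that it is defined over $l_0$, i.e., lies in $l\bar E_0$. Since $E_i|E_0$ and $E_j|E_0$ are regular, this intersection is linearly disjoint from $L_i$ and from $L_j$. Hence $L_i$ and $L_j$ are linearly disjoint over $L_0$.

Descend these two extensions to a level $L\subset L_0$ defined over $l_0$. The divisor $H=\{a_i=a_j\}$ on a model of $L$ is the preimage of a line in the $(x,y)$-plane. This line is generic over $l_i$, and also over $l_j$. So $L_i$, $L_j$, $u_i$ and $u_j$ are unramified along $H$. The residue of \eqref{eqn:st} shows that $u_i/u_j$ is an $\ell$-th power in $l(H)\otimes_LL_i\otimes_LL_j$. As in Proposition~\ref{prop:descent}, $u_i^d/\mathrm Nu_i$ is an $\ell$-th power in $l(H)\otimes_LL_i$, where $d=[L_i:L]$. By Bertini's theorem, $u_i^d=\mathrm Nu_i$ in $\rH^1(L_i)$.

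Passing to an uncountable subfamily, we may assume that all $u_i$ lie in $\rH^1(l(Y))$. Here $Y$ is a fixed smooth affine model of a level, defined over $l_0$, on which $x,y$ are regular. Call a prime divisor of $Y$ {\em moving} if it is not defined over $l_0$. A class which is unramified along all moving divisors comes from $l_0(Y)$, and there are only countably many of those. So we may assume that either all $u_i$ equal one class $u_0$, or each $u_i$ is ramified along a moving divisor. Steps 2 and 3 treat the second case.

\step{2} Let $u_i$ be ramified along a moving divisor $D$, and let $j$ be independent of $i$. Then $D$ is defined over $l_i$ and not over $l_j$. Restriction to $D$ embeds $l_0(Y)$ into $l_i(D)$, and the map $(x,y)$ is nonconstant on $D$. The residue of \eqref{eqn:st} gives
\begin{equation}\label{eqn:res}
u_j=a_j-a_i\quad\text{in }\rH^1(l(D)).
\end{equation}
Let $s$ be a generic point, over $l_il_j$, of a component of $D\cap\{a_j=a_i\}$. By \eqref{eqn:res}, $s$ lies on a divisor along which $u_j$ is ramified. So the point
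$$
(s,a_i(s))=(s,a_j(s))\in Y\times\A^1
$$
has transcendence degree $n-1$ over $l_i$, at most $n-1$ over $l_j$, and $n-2$ over $l_il_j$, where $n=\dim Y$. Since $l_i,l_j$ are independent, submodularity of transcendence degree shows that it has transcendence degree at most $n$ over $l_0$.

Thus the restriction of $a_i$ to $D$ is algebraic over $l_0(Y)$. Let $Q$ be its minimal polynomial. Apply Bertini's theorem to the hypersurface $\{Q=0\}\subset Y\times\A^1$. It shows that $D$ is the only moving zero of $Q(a_i)$, and that its multiplicity is a power of $p$.

\step{3} Applying Step 2 to all moving components of $u_j$, we can write
$$
u_j=u'\prod_\kappa Q_\kappa(a_j)^{m_\kappa}.
$$
Here $u'$ comes from $l_0(Y)$, the $Q_\kappa$ are distinct monic irreducible polynomials over $l_0(Y)$, and $m_\kappa\ne0$ in $\F_\ell$.

Restrict to a finite cover of $D$, defined over $l_i$, on which all $Q_\kappa$ split. For distinct roots $\theta$, the divisors $\{a_j=\theta\}$ are generic hyperplane sections without common components, and their multiplicities are powers of $p$. Comparing with \eqref{eqn:res}, we find that there is only one root $\theta$, that it equals $a_i$ on $D$, and that $a_j-\theta$ occurs with exponent $1$ modulo $\ell$. So $\theta$ is purely inseparable over $l_0(Y)$. In particular $\theta\in E$, it is determined by $D$, and $u_j=u'(\theta-a_j)$.

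Now \eqref{eqn:res} says that $u'$ is trivial on the generic hyperplane section $D=\{\theta=a_i\}$. Hence $u'=1$. Thus $u_j=\theta-a_j$ for all but countably many $j$.

\step{4} Let $a\in E$ be arbitrary, with $a\ne\theta$ in the second case. Choose a level containing $a$, $u(a)$, and $u_0$ or $\theta$. Choose $j$ so that $a_j$ is generic over a field of definition of these data. The residue of \eqref{eqn:st} along $\{a_j=a\}$ shows that on this divisor $u(a)$ agrees with $u_0$, respectively with $\theta-a$. By Bertini's theorem, the same equality holds in $\rH^1(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:section}]
Put $\pi(f)=\infty$ or $\pi(f)=\theta$, according to the two cases of Proposition~\ref{prop:value}, and $\pi(f)=f$ for $f\in E$. Then $\pi(f)=\theta$ if and only if $\psi(f-a)=\theta-a$ for almost all $a\in E$. Clearly, $\pi(cf+c')=c\pi(f)+c'$, for $c\in E^\times$ and $c'\in E$.

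We need two observations. First, a class orthogonal to almost all elements of $E^\times$ is trivial. Indeed, a nontrivial class is nontrivial on some divisor of a level, so it pairs nontrivially with a local equation of this divisor. Second, let $f_1+f_2=f_3$ in $F^\times$, and let $\psi(f_1),\psi(f_2)$ be represented by $e_1,e_2\in E^\times$, with $e_1+e_2\ne0$. Subtracting two instances of \eqref{eqn:three} gives
\begin{equation}\label{eqn:rule}
\{e_1/e_2,\ \psi(f_3)/(e_1+e_2)\}=0.
\end{equation}

Let $\pi(f)=\theta$ and $\pi(f')=\theta'$ be finite. Fix $c\in E$ different from $\theta+\theta'$ and $f+f'$. Apply \eqref{eqn:rule} to
$$
(f-a)+(f'-c+a)=f+f'-c.
$$
As $a$ varies, $e_1/e_2=(\theta-a)/(\theta'-c+a)$ takes almost all values, while $e_1+e_2$ is fixed. Hence $\pi(f+f')=\theta+\theta'$.

For products we may now assume that $\theta=\theta'=1$. The same argument applies to
$$
f'(f-a)+a(f'-c/a)=ff'-c,
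$$
with $e_1=1-a$ and $e_2=a-c$. It gives $\pi(ff')=1$.

Finally, if $\pi(f)=\infty$, then
$$
\psi(1/f-a)=a\,\psi(f-1/a)/\psi(f)=a,
$$
so that $\pi(1/f)=0$. Thus $\{\pi\ne\infty\}$ is a valuation ring containing $E$, with residue map $\pi$. Taking $a=0$ shows that $\psi(f)=\pi(f)$ for units.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:index}]
Let $E\subset\bar L$ be the fixed field of the Sylow subgroup. A zero-cycle of degree prime to $\ell$ exists if and only if $X(E)\ne\emptyset$. A point embeds $E(X)$ into an iterated Laurent series field over $E$, whose Galois group splits over $G_E$. Conversely, a section gives a retraction of rings $\rH^*(E(X))\ra\rH^*(E)$. The center on $X_E$ of the valuation from Theorem~\ref{thm:section} is an $E$-point.
\end{proof}

\section{Countable ground fields}\label{sect:countable}

\begin{prop}\label{prop:countable}
Let $k$ be countable, $n\ge2$, and $F$ the fixed field of $P=P_{k,n}$. Then $P$ has automorphisms which are not induced by automorphisms of $\bar F$.
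\end{prop}

\begin{proof}
Fix $x\in F\setminus k$.

\step{1} {\em For every open normal $N\subseteq P$, there is a $k$-automorphism $\sigma$ of $\bar F$ which preserves $F$, acts trivially on $P/N$, and makes $\sigma(x)$ algebraically independent of $x$.}

Put $\Delta=P/N$. The corresponding extension of $F$ comes from a $\Delta$-torsor $Z\ra X$, where $X$ is a smooth model of a level $K\ni x$. The variety $W=(Z\times Z)/\Delta$ has two projections to $X$, and the two pullbacks of $Z$ are isomorphic. It contains $X$ as the diagonal.

Compactify $W$ so that both projections extend to morphisms to a projective model of $X$. Intersect $n$ general hypersurfaces containing the diagonal, from the $\ell$-th power of a sufficiently ample line bundle. By Bertini's theorem, the intersection is the sum of the diagonal and an irreducible variety $X'$ of dimension $n$. Its total degree under either projection is divisible by $\ell$, so $X'$ has degree $\equiv-1\pmod\ell$ under both. Since $n\ge2$, the two pullbacks of $x$ to $X'$ are algebraically independent.

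The field $F$ has no nontrivial extensions of degree prime to $\ell$. So $k(X')$ embeds into $F$ over the first copy of $K$. The second copy gives another embedding of $K$ as a level of $F$. By conjugacy of Sylow subgroups, it extends to an automorphism of $F$. This automorphism preserves the isomorphism class of the torsor $Z_F$. Hence a suitable extension to $\bar F$ acts trivially on $P/N$.

\step{2} The group $\Aut(P)$ is Polish. A basis of neighborhoods of the identity is given by the subgroups acting trivially on the quotients $P/N$. For $y\in F\setminus k$, let $\mathcal A_y$ be the closed set of automorphisms whose action on $\rH^1(F)$ maps the image of $k(x)^\times$ into that of $k(y)^\times$. Every automorphism induced by $\bar F$ lies in one of these countably many sets.

If some $\mathcal A_y$ had an interior point, this automorphism would map the images of both $k(x)^\times$ and $k(\sigma(x))^\times$ into that of $k(y)^\times$, for some $\sigma$ as in Step 1. These two images would then be orthogonal, contradicting Lemma~\ref{lemm:symbol}. By Baire's theorem, the sets $\mathcal A_y$ do not cover $\Aut(P)$.
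\end{proof}

\end{document}
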